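\documentclass[11pt, letterpaper]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{parskip}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Rd}{\mathbb{R}^4_\uparrow}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
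\newcommand{\eqd}{\stackrel{d}{=}}

\title{A Cameron--Martin theorem for geodesics in the directed landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dauvergne and Vir\'ag asked whether the length of a geodesic in the directed landscape can be read off from its shape. We prove that it cannot: given the shape, the length has a strictly positive density on the whole real line. This comes from a quasi-invariance theorem. Adding a nonzero continuous potential of compact support makes the law of the directed landscape singular, but it does not change the null sets of the joint law of the geodesics between two bounded intervals and their weight functions. We deduce that the law of the directed geodesic is quasi-invariant under every $C^2$ shift that fixes its endpoints. The main step is a bound of sharp order for Brownian last passage percolation across $n$ lines: one set of size $O(n)$ contains the geodesics of all perturbations of the environment that are subcritical at small scales.
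\end{abstract}

\tableofcontents

\section{Introduction}

An \textbf{environment} is a sequence $f=(f_i, i\in\Z)$ of continuous real functions on $\R$. Order $\R\times\Z$ coordinatewise, and call $\R\times\{i\}$ line $i$. If $p=(x,i)\le q=(y,j)$, then a \textbf{path} from $p$ to $q$ is a set $\gamma=\bigcup_{k=i}^j[z_k,z_{k+1}]\times\{k\}$ with $x=z_i\le\dots\le z_{j+1}=y$. Its \textbf{length}, and the \textbf{last passage value} from $p$ to $q$, are
$$
\|\gamma\|_f=\sum_{k=i}^j \big(f_k(z_{k+1})-f_k(z_k)\big),\qquad f[p\to q]=\max_\gamma\|\gamma\|_f .
$$
Maximizing paths are \textbf{geodesics}. Now let $B$ be an environment of independent two-sided standard Brownian motions, and write $(x,s)_n=(sn+2xn^{2/3},\lfloor sn\rfloor)$. Dauvergne, Ortmann and Vir\'ag \cite{DOV} proved that
\begin{equation}\label{E:limit}
n^{-1/3}\Big(B[(x,s)_n\to(y,t)_n]-2(t-s)n-2(y-x)n^{2/3}\Big)\longrightarrow \cL(x,s;y,t)
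\end{equation}
in law, uniformly on compact subsets of $\Rd=\{(x,s;y,t)\in\R^4:s<t\}$. The random continuous function $\cL$ is the \textbf{directed landscape}, the central limit object of the Kardar--Parisi--Zhang universality class.

The limit has its own paths and geodesics. A continuous function $\pi:[s,t]\to\R$ is given the length
$$
\|\pi\|_\cL=\inf\sum_{j=1}^k\cL(\pi(r_{j-1}),r_{j-1};\pi(r_j),r_j),
$$
where the infimum is over all partitions $s=r_0<\dots<r_k=t$. For each $u=(x,s;y,t)\in\Rd$, almost surely exactly one path $\pi_u$ from $(x,s)$ to $(y,t)$ has length $\cL(u)$. Its \textbf{weight function} is $W_u(r)=\|\pi_u|_{[s,r]}\|_\cL$, with $W_u(s)=0$.

Geodesics carry a great deal of information about $\cL$. Dauvergne \cite[Theorem 1.5]{Dau} proved that the shapes $\pi_{(x,s;y,t)}$, $x,y\in\Q$, determine the whole function $\cL(\cdot,s;\cdot,t)$. A footnote to that theorem records a question of Dauvergne and Vir\'ag: is $\cL(u)$ already a function of the single path $\pi_u$? We show that it is not. In fact, the shape of a geodesic rules out no set of lengths of positive measure.

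\begin{theorem}\label{T:length}
Let $\pi$ be the geodesic from $(0,0)$ to $(0,1)$, let $W$ be its weight function, and let $0<t_1<\dots<t_k\le 1$. Almost surely, the conditional law of $(W(t_1),\dots,W(t_k))$ given $\pi$ has a strictly positive Lebesgue density on $\R^k$. In particular, $\cL(0,0;0,1)=W(1)$ is not a measurable function of $\pi$.
\end{theorem}

Theorem \ref{T:length} is a special case of a Cameron--Martin principle for geodesics, which we describe next. Throughout the paper, $X\ll Y$ means that the law of $X$ is absolutely continuous with respect to that of $Y$, and $X\sim Y$ means that $X\ll Y$ and $Y\ll X$. Families of random functions carry the product $\sigma$-algebra.

\subsection{Potentials}

A \textbf{potential} is a continuous function $V:\R^2\to\R$ such that $|V(x,t)|\le c(1+|x|)$ for some $c$. We add it to the directed landscape by setting
$$
\|\pi\|_\cL^V=\|\pi\|_\cL+\int_s^tV(\pi(r),r)\,dr,\qquad \cL^V(x,s;y,t)=\sup_\pi\|\pi\|^V_\cL,
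$$
with the supremum over paths from $(x,s)$ to $(y,t)$. Maximizers exist (Lemma \ref{L:compact}), and we call them \textbf{$V$-geodesics}. When the $V$-geodesic for $u$ is unique we denote it by $\pi^V_u$, and we set $W_u^V(r)=\|\pi^V_u|_{[s,r]}\|^V_\cL$.

Call a set $\Lambda\subset\Rd$ \textbf{admissible} if it is countable and bounded, and its time coordinates take only finitely many values. The basic example is $\{(x,0;y,1):x,y\in\Q\cap[-b,b]\}$.

\begin{theorem}\label{T:potential}
Let $\Lambda$ be admissible and let $V$ be a potential. Almost surely the $V$-geodesic is unique for every $u\in\Lambda$, and
$$
(\pi^V_u,W^V_u)_{u\in\Lambda}\ll(\pi_u,W_u)_{u\in\Lambda}.
$$
If $V$ has compact support, then $(\pi^V_u,W^V_u)_{u\in\Lambda}\sim(\pi_u,W_u)_{u\in\Lambda}$.
\end{theorem}

\begin{remark}
Theorem \ref{T:potential} is not inherited from a statement about the whole landscape. If $V\not\equiv0$ has compact support, then $\cL^V$ and $\cL$ are mutually singular, already on a bounded countable subset of $\Rd$; see Proposition \ref{P:singular}. Thus the restriction on time coordinates cannot be dropped.
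\end{remark}

\subsection{Consequences}

A potential that depends only on time changes lengths and leaves geodesics in place, which gives Theorem \ref{T:length}. A potential that is linear in space bends geodesics, which gives quasi-invariance under shifts.

\begin{theorem}\label{T:CM}
Let $\pi,W$ be as in Theorem \ref{T:length}. Let $\phi\in C^2[0,1]$ and $h\in C^1[0,1]$ satisfy $\phi(0)=\phi(1)=h(0)=0$. Then
$$
(\pi+\phi,\;W-2\phi'\pi+h)\sim(\pi,W).
$$
In particular, $\pi+\phi\sim\pi$.
\end{theorem}

The closest earlier absolute continuity theorem for $\pi$ that we know of is due to Tassopoulos and Sarkar \cite{TS}. They compare the increment processes of $\pi$ started from two different times, which amounts to changing boundary data at the two ends of a time interval. In Theorem \ref{T:CM} the path is perturbed at all times.

Next, Theorem \ref{T:length} survives conditioning on infinitely many geodesics.

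\begin{theorem}\label{T:bounded}
Let $\Lambda$ be admissible and let $u\in\Lambda$. Almost surely, the conditional law of $\cL(u)$ given all the shapes $(\pi_{u'})_{u'\in\Lambda}$ has a strictly positive Lebesgue density on $\R$.
\end{theorem}

The reconstruction in \cite[Theorem 1.5]{Dau} ends with an ergodic average over distant endpoints. Theorem \ref{T:bounded} shows that distant endpoints are necessary. Reconstruction from trees of semi-infinite geodesics has been studied by Rahman and Vir\'ag \cite{RV}. In a different direction, Bhatia \cite{Bha24} showed that $\cL$ is not recovered by metrically gluing the two sides of a geodesic. His result concerns one specific procedure, while ours concern all measurable functions of the shapes.

\subsection{The trace of perturbed geodesics}

In Brownian last passage percolation, a potential is a drift of order $n^{-2/3}$ on a region of size $n^{5/3}$. Its squared Cameron--Martin norm is of order $n^{1/3}$, so the classical theorem gives nothing in the limit. We would like to pay for the drift only where geodesics can go. For this we write
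\begin{equation}\label{E:split}
B=(1-n^{-1/3})^{1/2}B'+n^{-1/6}\xi,
\end{equation}
where $B',\xi$ are independent Brownian environments, and we reveal $B'$. Suppose that $B'$ tells us a set $A$ containing all relevant geodesics, both with and without the drift. Putting the drift on $A$ alone is a shift of $\xi$ of squared norm $O(|A|/n)$, where $|A|$ is the sum of the Lebesgue measures of $A$ on all lines. So we need $A$ to be, up to a constant, no larger than a single path.

Here is the precise statement. For $b\ge1$ define the \textbf{window}
$$
\cW=\cW(b)=\{(x,i)\in\R\times\Z:0\le i\le n,\ |x-i|\le bn^{2/3}\}.
$$
Let $\cP_m$ be the set of pairs $p,q\in\cW$ with $q-p=(d,m)$ for some $d\in[0,4m]$. Call $m$ \textbf{dyadic} if $m\in\{1,2,4,\dots\}$. An environment $f$ is \textbf{$(\alpha,\Gamma)$-close} to $B$ if
$$
\big|f[p\to q]-B[p\to q]\big|\le\Gamma n^{1/3}(m/n)^\alpha\qquad\text{for all dyadic }m\le n\text{ and }(p,q)\in\cP_m .
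$$
For a finite set $T\subset[0,1]$, a \textbf{$T$-crossing} is a path contained in $\cW$ whose endpoints lie on two different lines of the form $\lfloor tn\rfloor$, $t\in T$.

\begin{theorem}\label{T:trace}
Fix $\alpha>1/3$, $b,\Gamma\ge1$, $\eta>0$ and a finite set $T\subset[0,1]$. There is a constant $C$ with the following property. For all large $n$ there is a random Borel set $A\subset\cW$, defined from $B$ and independent auxiliary randomness, such that:
\begin{enumerate}[nosep]
\item $\E|A|\le Cn$.
\item With probability at least $1-\eta$, the set $A$ contains every $T$-crossing that is a geodesic in some environment $(\alpha,\Gamma)$-close to $B$.
\end{enumerate}
\end{theorem}

The noise level $n^{-1/3}$ in \eqref{E:split} is the threshold between stability and chaos for geodesics, identified by Ganguly and Hammond \cite{GH} following Chatterjee \cite{Cha}. The closest precursor of Theorem \ref{T:trace} is due to Bhatia \cite{Bha26a}. For a resampling dynamics run up to this threshold, he bounds the expected size of the bulk trace of geodesics by $n\exp(C(\log\log n)^2)$. We share two ideas with his papers \cite{Bha26a,Bha26b}: noise of level $\tau$ moves passage times across $m$ lines by only $\sqrt{\tau m}$, and so a critical perturbation is increasingly subcritical on smaller scales. Our application cannot afford any divergent factor, so we must lose only a summable amount from one scale to the next.

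We achieve this with Pitman transforms. A point on a perturbed geodesic is a near-maximizer of a sum of two stationary profiles, with one pair of directions for each scale. Burke's theorem lets us resample the maximum for the finest scale while moving all the other maxima by no more than it moves. This gives a recursion over scales with leading constant exactly one (Proposition \ref{P:multiscale}).

\section{Estimates for Brownian last passage percolation}

\subsection{Basics}

We have $f[p\to v]+f[v\to q]\le f[p\to q]$ for $p\le v\le q$, with equality if $v$ lies on a geodesic. Suppose that one path enters some line weakly to the left of another, and leaves the same or a later line weakly to the right of it. Then the two paths meet. If geodesics from $p$ to $q$ and from $p'$ to $q'$ meet, then switching them at a common point gives
\begin{equation}\label{E:cross}
f[p\to q]+f[p'\to q']\le f[p\to q']+f[p'\to q].
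\end{equation}
The law of Brownian last passage percolation is invariant under translations and under rotation of $\R\times\Z$ by a half turn.

We write $X=O_*(\sigma)$ if $(\E|X|^\kappa)^{1/\kappa}\le C_\kappa\sigma$ for every $\kappa\ge1$. Constants may depend on fixed parameters such as $b$, but never on $n$, on a scale or on a location. The first lemma is Kolmogorov's chaining bound, see \cite[Theorem 11.1]{LT}.

\begin{lemma}\label{L:chain}
Fix $b,d$ and $a>0$. Let $Z$ be a continuous process on a subset of $[-b,b]^d$ with $Z(x)=O_*(1)$ and $Z(x)-Z(y)=O_*(|x-y|^a)$. Then $\sup|Z|=O_*(1)$.
\end{lemma}

Let $\bar B[p\to q]=B[p\to q]-\E B[p\to q]$.

\begin{lemma}\label{L:basic}
\begin{enumerate}[nosep,label=(\roman*)]
\item For $m\ge1$, if $q-p$ equals $(d,m)$ or $(d,m-1)$, then $B[p\to q]=2\sqrt{md}+O_*(d^{1/2}m^{-1/6})$. Also $\E B[p\to p+(d,m)]=e_m\sqrt d$, where $e_m=2\sqrt m+O(m^{-1/6})$.
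\item Moving one endpoint a distance $\delta$ along its line changes $\bar B[p\to q]$ by $O_*(\sqrt\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The process $d\mapsto B[(0,1)\to(d,m)]$ is the top line of an $m$-particle Dyson Brownian motion \cite{OY02}. Part (i) follows from Brownian scaling and the tail bounds for the top GUE eigenvalue \cite[Theorem 1]{LR}, with Gaussian concentration for the far tails.

For (ii) we use log-concavity, as in Wu \cite{Wu}. By the Karlin--McGregor formula, the positions $(a,a')$ of Dyson Brownian motion at two positive times have a density with respect to those of independent Brownian motions. It is supported on ordered vectors, where it is proportional to
$$
P(a,a')\prod_{i<j}(a_i-a_j)(a_i'-a_j').
$$
Here $P(a,a')$ is the probability that independent bridges from $a$ to $a'$ stay ordered, which is log-concave by Pr\'ekopa's theorem. So the density is log-concave. By \cite[Theorem 5.1]{BL}, the centered absolute moments of any linear functional are then at most their Gaussian values. This handles the endpoint $q$, and rotation handles $p$.
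\end{proof}

The next lemma lets us move an endpoint to another line.

\begin{lemma}\label{L:time}
Let $r\in\N$, $\mu\in[1/2,2]$ and $z_0=r/\mu^2$. Let $\psi$ be a random continuous function on an interval $I\subset[0,\infty)$ containing $z_0$. Suppose that $\E\psi(z)\le\E\psi(z_0)-\mu(z-z_0)$, and that the increments of $\psi-\E\psi$ over a distance $\delta$ are $O_*(\sqrt\delta)$. Then
$$
\sup_{z\in I}\big(B[(0,1)\to(z,r)]+\psi(z)-\psi(z_0)\big)=2r/\mu+O_*(r^{1/3}).
$$
\end{lemma}

\begin{proof}
Let $Z(z)$ be the expression under the supremum. Taking $z=z_0$ gives the lower bound. For the upper bound let $\zeta=|z-z_0|/r^{2/3}$, so that $z+z_0\le Cr(1+\zeta)$. By Lemma \ref{L:basic}(i),
$$
\E Z(z)-\frac{2r}\mu\le-\mu(\sqrt z-\sqrt{z_0})^2+Cr^{-1/6}\sqrt z\le r^{1/3}\big(-c\zeta+C(1+\zeta)^{1/2}\big).
$$
By Lemmas \ref{L:chain} and \ref{L:basic}, the supremum of $|Z-\E Z|$ over $\{\zeta\le2^l\}$ is $O_*(2^{l/2}r^{1/3})$. Summing over $l\ge0$ with weights $2^{-2l/3}$ gives $|Z-\E Z|\le\Xi r^{1/3}(1+\zeta)^{2/3}$ on $I$, with $\Xi=O_*(1)$. Hence $\sup Z\le 2r/\mu+Cr^{1/3}(1+\Xi)^3$.
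\end{proof}

We now prove a uniform shape bound and a uniform stability bound. Versions of the second appear in \cite{Bha26a,Bha26b}.

\begin{prop}\label{P:uniform}
Let $B,B'$ be as in \eqref{E:split} and fix $b\ge1$, $\ep\in(0,1)$. There is $\Xi=O_*(1)$ such that for all dyadic $m\le n$ and all $(p,q)\in\cP_m$, with $q-p=(d,m)$,
\begin{align}
\big|B[p\to q]-2\sqrt{md}\big|&\le\Xi\,m^{1/3}(n/m)^\ep,\label{E:shape}\\
\big|B[p\to q]-B'[p\to q]\big|&\le\Xi\,n^{1/3}(m/n)^{1/2-\ep}.\label{E:stable}
\end{align}
\end{prop}

\begin{proof}
We may take $n$ large. Fix $m$. Let $Z(p,q)$ be either $\bar B[p\to q]$ or $B[p\to q]-B'[p\to q]$, and let $\sigma$ be $m^{1/3}$ or $n^{-1/6}m^{1/2}$ respectively. Then $Z(p,q)=O_*(\sigma)$. In the first case this is Lemma \ref{L:basic}(i). In the second, write $B=aX+a'Y$ and $B'=aX-a'Y$, with $X,Y$ independent Brownian environments and $0\le a'\le n^{-1/6}$. Given $X$, the two last passage values have the same law, and each is the maximum of a Gaussian process with variances at most $4\sigma^2$. Gaussian concentration about their common conditional mean gives the bound.

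Embed $\cP_m$ in $[-b,b]^3$ by sending $((x,i),(y,j))$ to $(i/n,(x-i)/n^{2/3},(y-j)/n^{2/3})$. We claim that for two pairs at distance $\varrho$,
\begin{equation}\label{E:twopoint}
\bar B[p\to q]-\bar B[p'\to q']=O_*\big(n^{1/3}(n/m)^4\varrho^{1/3}\big).
\end{equation}
If $\varrho\ge(m/n)^{10}$, this follows from the one-point bound. If $p,p'$ lie on the same line, it follows from Lemma \ref{L:basic}(ii). Otherwise we may assume that $p'$ is $r$ lines after $p$, where $1\le r\le n\varrho\le m$, and then $m\ge n^{9/10}$. Apply Lemma \ref{L:time} to the last passage values from the line of $p$ to $q$. Their mean is concave, with slope $-\mu$ at $p$, where $\mu=e_m/(2\sqrt d)=1+O(n^{2/3}/m)$. So moving $p$ to $p-(r/\mu^2,r)$ changes $\bar B[p\to q]$ by $O_*(r^{1/3})$. By Lemma \ref{L:basic}(ii),
$$
\bar B[p-(r,r)\to q]-\bar B[p\to q]=O_*\big(r^{1/3}+(rn^{2/3}/m)^{1/2}\big).
$$
By rotation, the same bound holds for moving $q$ to $q+(r,r)$. These two bounds compare both $\bar B[p\to q]$ and $\bar B[p+(r,r)\to q+(r,r)]$ with $\bar B[p\to q+(r,r)]$. A final use of Lemma \ref{L:basic}(ii) proves \eqref{E:twopoint}.

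Since $\sigma\ge n^{1/3}(m/n)$, the increments of $Z/\sigma$ are
$$
O_*\big(\min\{1,(n/m)^5\varrho^{1/3}\}\big)=O_*\big((n/m)^{\ep/2}\varrho^{\ep/30}\big).
$$
Lemma \ref{L:chain} gives $\sup_{\cP_m}|Z|=O_*(\sigma(n/m)^{\ep/2})$. Divide by $\sigma(n/m)^\ep$ and sum over dyadic $m$. Lemma \ref{L:basic}(i) controls the mean in \eqref{E:shape}.
\end{proof}

\subsection{Pitman transforms}

In this subsection all functions are continuous on $\R$ and have a \textbf{slope} $\operatorname{sl}f=\lim_{|x|\to\infty}f(x)/x$. Define
$$
\sR_fg(x)=f(x)+\sup_{z\ge x}(g-f)(z),\qquad \sL_fg(x)=f(x)+\sup_{z\le x}(g-f)(z),
$$
the first when $\operatorname{sl}g<\operatorname{sl}f$ and the second when $\operatorname{sl}g>\operatorname{sl}f$. Both have the slope of $g$. The \textbf{right increments} of $f$ at $x$ are the values $f(y)-f(x)$, $y\ge x$, and \textbf{left increments} are defined similarly. By default $x=0$. The right increments of $\sR_fg$ depend only on those of $f$ and $g$. The left increments of $\sL_fg$ depend only on those of $f$ and $g$.

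If $\operatorname{sl}f>\operatorname{sl}g$, the \textbf{Pitman transform} of $(f,g)$ is the pair $\hat g=\sR_fg$, $\hat f=f+g-\hat g$. We need three identities. They belong to the theory of sorting by Pitman transforms developed in \cite{BBO,Dau,DV}, and we include the short proofs.

\begin{lemma}\label{L:pitman}
Let $D=g-f$, $S(x)=\sup_{z\ge x}D(z)$ and $\hat D=\hat f-\hat g=D-2S$. Then
\begin{equation}\label{E:inverse}
\sup_{z\le x}\hat D(z)=-S(x).
\end{equation}
Moreover,
\begin{enumerate}[nosep,label=(\roman*)]
\item $f=\sL_{\hat g}\hat f$;
\item $\sR_f\sR_g\psi=\sR_{\hat g}\sR_{\hat f}\psi$ if $\operatorname{sl}\psi<\operatorname{sl}g$;
\item $\sR_f\sL_g\psi=\sL_{\hat g}\sR_{\hat f}\psi$ if $\operatorname{sl}g<\operatorname{sl}\psi<\operatorname{sl}f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\hat g=f+S$ and $\hat f=g-S$. We claim that for $x\le w$,
\begin{equation}\label{E:kernel}
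\max_{[x,w]}\hat D=\max_{[x,w]}D-S(x)-S(w).
\end{equation}
This is clear if $S(x)=S(w)$. Otherwise $\max_{[x,w]}D=S(x)$. On $[x,w]$ we have $\hat D\le-S\le-S(w)$, with equality at the last point of $[x,w]$ where $D\ge S(w)$. This proves \eqref{E:kernel}. Letting $x\to-\infty$ gives \eqref{E:inverse}, and hence (i). By \eqref{E:kernel}, both sides of (ii) equal $f(x)+\sup_{w\ge x}[(\psi-g)(w)+\max_{[x,w]}D]$ at $x$. By \eqref{E:inverse} and the identity $S(x)+S(w)-S(x\wedge w)=S(x\vee w)$, both sides of (iii) equal $f(x)+\sup_{w\in\R}[(\psi-g)(w)+S(x\vee w)]$.
\end{proof}

\subsection{Brownian inputs and the stationary horizon}

All Brownian motions have variance one. Statements about the law or independence of functions on $\R$ refer to their increments. We use the Brownian \textbf{Burke theorem} \cite{OY01}: if $f,g$ are independent two-sided Brownian motions with drifts $a>a'$, then so are $\hat f,\hat g$.

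\begin{lemma}\label{L:resample}
Let $G,H$ be independent Brownian motions on $[0,\infty)$, started at $0$, whose drifts sum to $-\nu<0$. Let $S(x)=\sup_{y\ge x}(G+H)(y)$ and $M=S(0)$. Then $M$ is exponential of rate $\nu$. There is a continuous nondecreasing $\chi:[0,\infty)\to[0,M]$ with $\chi(0)=0$, determined by $(G,H)$, such that
$$
(G-\chi,\ H-\chi,\ S-M-\chi)\quad\text{is independent of }M.
$$
\end{lemma}

\begin{proof}
The law of $M$ is classical. Extend $G,H$ to two-sided motions and take $f=-G$, $g=H$. Then $\hat D(0)=-2M$, so \eqref{E:inverse} gives $M=\sup_{z\le0}\hat D(z)-\hat D(0)$. By Burke's theorem, $M$ is independent of the right increments of $\hat f,\hat g$. Set $I(x)=\max_{[0,x]}\hat D-\hat D(0)$ and $\chi=M\wedge I$. By \eqref{E:inverse}, $S=2M-M\vee I$ on $[0,\infty)$. Therefore
$$
S-M-\chi=-I,\qquad G-\chi=-(\hat g-\hat g(0))-I,\qquad H-\chi=\hat f-\hat f(0)-I.
$$
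All three are functions of the right increments of $\hat f,\hat g$.
\end{proof}

Let $\beta_0,\dots,\beta_K$ be independent two-sided Brownian motions with drifts $a_0>\dots>a_K$, and set
$$
Y_k=\sR_{\beta_0}\cdots\sR_{\beta_{k-1}}\beta_k\quad(0\le k\le K),\qquad X_k=\sR_{\beta_1}\cdots\sR_{\beta_{k-1}}\beta_k\quad(1\le k\le K).
$$
Thus $Y_k=\sR_{\beta_0}X_k$. A family of processes is a \textbf{horizon} if, when listed by decreasing drift, it has the law of $(Y_k)_{k\ge0}$ for some choice of drifts. These are the marginals of the stationary horizon \cite{FS,Bus,SS}, and they are invariant under spatial translation. Parts (i) and (ii) below are known, see \cite{SS,DV}. Part (iii) is a version for many directions of an independence property in \cite{BBS,Shen}.

\begin{lemma}\label{L:horizon}
\begin{enumerate}[nosep,label=(\roman*)]
\item $(Y_k)_{k\ge1}\eqd(X_k)_{k\ge1}$. Hence consecutive members of a horizon form a horizon, and each member is a Brownian motion with drift.
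\item There is a horizon $(\hat Y_k)_{k<K}$, independent of $Y_K$, with $Y_k=\sL_{Y_K}\hat Y_k$ for $k<K$. Hence $(Y_k(-\,\cdot))_k$ is a horizon.
\item For each $j$, the left increments of $\beta_0$ and of $(X_k,Y_k)_{1\le k\le j}$ are jointly independent of the right increments of $(Y_k)_{k>j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an index $l$ and move it to the front as follows. Let $g_l=\beta_l$. For $r=l-1,\dots,0$, let $(g_r,\hat\beta_r)$ be the Pitman transform of $(\beta_r,g_{r+1})$, so that $g_r=\sR_{\beta_r}g_{r+1}$. Let $\hat\beta_r=\beta_r$ for $r>l$. By Burke's theorem, $g_0=Y_l$ and $(\hat\beta_r)_{r\ne l}$ are independent Brownian motions with drifts $a_l$ and $(a_r)_{r\ne l}$. Build $\hat Y_k,\hat X_k$, $k\neq l$, from the list $(\hat\beta_r)_{r\ne l}$. Repeated use of Lemma \ref{L:pitman}(ii) gives the first identity below. For the other two, write $\beta_k=\sL_{g_k}\hat\beta_k$ and use Lemma \ref{L:pitman}(iii) repeatedly:
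\begin{equation}\label{E:extract}
Y_k=\sR_{g_0}\hat Y_k\ \ (k>l),\qquad Y_k=\sL_{g_0}\hat Y_k\ \ (k<l),\qquad X_k=\sL_{g_1}\hat X_k\ \ (1\le k<l).
\end{equation}
Part (i) follows by induction on $K$, taking $l=1$. Part (ii) is the case $l=K$. The reflection claim follows by induction, since reflection exchanges $\sL$ and $\sR$.

For (iii), use induction on $K-j$ and take $l=j+1$. By \eqref{E:extract}, the right increments of $(Y_k)_{k>j}$ are functions of those of $g_0$ and $(\hat Y_k)_{k>l}$. We also have $\beta_0=\sL_{g_0}\hat\beta_0$ and $g_1=g_0+\hat\beta_0-\beta_0$. So the left increments in (iii) are functions of those of $g_0$, $\hat\beta_0$ and $(\hat X_k,\hat Y_k)_{1\le k\le j}$. The two sides of $g_0$ are independent of each other and of the hatted system. The inductive hypothesis for that system finishes the proof.
\end{proof}

The next proposition is the main estimate of the paper. Its constant does not depend on the number of scales $K$.

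\begin{prop}\label{P:multiscale}
Let $K\ge1$ and $1/2\ge\la_0>\dots>\la_K>0$. Let $(G_k)_{k=0}^K$ and $(H_k)_{k=0}^K$ be horizons with drifts $1-\la_k$ and $-1-\la_k$, and let $\beta$ be a driftless two-sided Brownian motion. Assume that these three objects are independent and that all the functions vanish at $0$. Set
$$
M_k=\sup_{y\ge0}(G_k+H_k)(y),\qquad J_k=\sup_{z\le0}(G_k-\beta)(z).
$$
Let $\delta_0,\dots,\delta_K>0$ and $1\le t_1<\dots<t_K$ satisfy $\delta_0\le1$ and
\begin{equation}\label{E:summable}
\sum_{k=1}^K\frac{\delta_k}{t_k}+\sum_{k=1}^{K-1}\frac{t_k}{t_{k+1}}+\sum_{k=0}^{K-1}\la_kt_{k+1}\le\frac12 .
\end{equation}
Then for an absolute constant $C$,
$$
\p(M_k\le J_k+\delta_k\text{ for all }0\le k\le K)\le C\la_K+e^{-t_1/8}.
$$
\end{prop}

\begin{proof}
\textbf{Step 1: resampling one maximum.} Fix $k<K$. We construct random variables $(N_j)_{j>k}$, jointly independent of $M_k$, such that
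\begin{equation}\label{E:sandwich}
N_j\le M_j\le N_j+M_k\qquad\text{for all }j>k.
\end{equation}
By Lemma \ref{L:horizon}(i) and (ii), we may assume that, up to additive constants, $G_j=\sL_{G_k}\hat G_j$ and $H_j=\sL_{H_k}\hat H_j$ for $j>k$, with the hatted functions independent of $(G_k,H_k,\beta)$. Apply Lemma \ref{L:resample} to $(G_k,H_k)$, and extend $S$ and $\chi$ to the negative axis by $S=M_k$ and $\chi=0$. Expanding the definition of $\sL$ gives
$$
M_j=\sup_{z,w\in\R}\Big[(\hat G_j-G_k)(z)+(\hat H_j-H_k)(w)+S(z\vee w)\Big]-\sup_{z\le0}(\hat G_j-G_k)(z)-\sup_{w\le0}(\hat H_j-H_k)(w).
$$
Define $N_j$ by the same formula, with $(G_k,H_k,S)$ replaced by $(G_k-\chi,H_k-\chi,S-M_k-\chi)$. The family $(N_j)_{j>k}$ is independent of $M_k$. The last two suprema are unchanged, and the expression in square brackets has decreased by
$$
M_k+\chi(z\vee w)-\chi(z)-\chi(w)=M_k-\chi(z\wedge w)\in[0,M_k].
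$$
This proves \eqref{E:sandwich}.

\textbf{Step 2: the recursion.} For $k\ge1$ let $P_k=\p(M_j\le\delta_j+t_k\text{ for all }j\ge k)$. For $1\le k<K$, let $Q$ be the probability that $N_j\le\delta_j+t_k$ for all $j>k$. The two sides of \eqref{E:sandwich} give
$$
P_k\le\p(M_k\le\delta_k+t_k)\,Q,\qquad P_{k+1}\ge\p(M_k\le t_{k+1}-t_k)\,Q.
$$
Since $M_k$ is exponential of rate $2\la_k$, we have $2\la_kse^{-2\la_ks}\le\p(M_k\le s)\le2\la_ks$. Therefore
$$
\frac{P_k}{t_k}\le\frac{1+\delta_k/t_k}{1-t_k/t_{k+1}}\;e^{2\la_kt_{k+1}}\;\frac{P_{k+1}}{t_{k+1}},\qquad \frac{P_K}{t_K}\le2\la_K(1+\delta_K/t_K).
$$
By \eqref{E:summable}, $P_1\le Ct_1\la_K$.

\textbf{Step 3: the finest scale.} Take $k=0$ in Step 1. Each $G_j-G_0$ is nondecreasing, so $J_j\le J_0$. Apply Lemma \ref{L:resample} also to $(G_0(-\,\cdot),-\beta(-\,\cdot))$. It shows that $J_0$ is exponential of rate $1-\la_0\ge1/2$, and gives a function $\chi'$ with values in $[0,J_0]$. In the formula for $N_j$, replace $G_0(z)$ by $G_0(z)-\chi'(-z)$ for $z\le0$, and call the result $N_j'$. Two suprema of opposite signs each increase by an amount in $[0,J_0]$, so $|N_j'-N_j|\le J_0$. Moreover $M_0$, $J_0$ and $(N_j')_{j\ge1}$ are independent.

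Let $Q'$ be the probability that $N'_j\le\delta_j+t_1/2$ for all $j\ge1$. By \eqref{E:sandwich}, the probability in the proposition is at most
$$
\p(J_0>t_1/4)+\p(M_0\le J_0+1)\,Q'\le e^{-t_1/8}+6\la_0Q'.
$$
By \eqref{E:sandwich} again, $P_1\ge\p(M_0\le t_1/4)\,\p(J_0\le t_1/4)\,Q'\ge c\la_0t_1Q'$. Step 2 now gives $\la_0Q'\le C\la_K$.
\end{proof}

\section{A set of linear size}

In this section we prove Theorem \ref{T:trace}. Decreasing $\alpha$ only enlarges the class of close environments, so we assume that $\alpha=1/3+5\ep$ with $0<\ep\le1/100$. We also assume that $|T|\ge2$. We will choose a small $\theta>0$ in terms of $\ep,b,\Gamma,\eta,T$, and then take $n$ large.

\subsection{Scales and stationary fields}

For $m\le n$ let
$$
\om(m)=(n/m)^\ep,\qquad\la(m)=m^{-1/3}\om(m),\qquad\delta(m)=m^{1/3}\om(m)^{-4}.
$$
The error allowed on $\cP_m$ in the definition of closeness is $\Gamma m^{1/3}\om(m)^{-5}$. Let $m_0$ be the largest dyadic number with $\delta(m_0)\le1$. As long as $m_k\le\theta n$, let $m_{k+1}$ be the largest dyadic number that is at most $m_k\om(m_k)$. For small $\theta$ this sequence is strictly increasing. Let $K_*$ be the last index with $m_k\le\theta n$, and abbreviate $\om(m_k),\la(m_k),\delta(m_k)$ to $\om_k,\la_k,\delta_k$. Since $\delta_0\in[1/2,1]$, the number $m_0$ is comparable to $\om_0^{12}$, and $\om_0$ is comparable to a positive power of $n$. In particular, $\la_0\to0$, $\la_0m_0\to\infty$ and $m_1\le n^{13\ep}$.

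Let $\mu$ range over $\{1\}\cup\{1\pm\la_k:k\le K_*\}$. Take horizons $(H^\mu(\cdot,n+1))_\mu$ with drifts $-\mu$ and $(G^\mu(\cdot,-1))_\mu$ with drifts $\mu$, independent of each other and of $B$. For $0\le i\le n$ set
$$
H^\mu(\cdot,i)=\sR_{-B_i}H^\mu(\cdot,i+1),\qquad G^\mu(\cdot,i)=\sL_{B_i}G^\mu(\cdot,i-1).
$$
By Lemma \ref{L:horizon}, both families are horizons on every line. The half turn $(x,i)\mapsto(n-x,n-i)$ preserves $\cW$ and the law of the construction, and exchanges $G$ with $H$. For $v\le w$ on lines $0,\dots,n$, the recursions give
\begin{equation}\label{E:super}
B[v\to w]\le H^\mu(v)-H^\mu(w),\qquad B[v\to w]\le G^\mu(w)-G^\mu(v).
\end{equation}
Given $v$, each later line contains a point $w$ with equality in the first bound. Given $w$, each earlier line contains a point $v$ with equality in the second.

For $v=(x,i)\in\cW$ define
\begin{align*}
\Phi^+_k(v)&=\sup_{y\ge x}\big[G^{1-\la_k}(y,i-1)+H^{1+\la_k}(y,i)\big]-G^{1-\la_k}(v)-H^{1+\la_k}(v),\\
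\Phi^-_k(v)&=\sup_{y\le x}\big[G^{1+\la_k}(y,i)+H^{1-\la_k}(y,i+1)\big]-G^{1+\la_k}(v)-H^{1-\la_k}(v).
\end{align*}
These measure how much a path can gain at scale $m_k$ by passing to the right or to the left of $v$. The half turn exchanges them. Let $r(i)$ be the distance from $i$ to $\{\lfloor tn\rfloor:t\in T\}$. If $r(i)\ge m_1$, let $K(i)$ be the largest $k\le K_*$ with $m_k\le r(i)$. Define
$$
A=\big\{v=(x,i)\in\cW:\ r(i)<m_1,\ \text{ or }\ \Phi^+_k(v)\vee\Phi_k^-(v)\le\delta_k\text{ for all }k\le K(i)\big\}.
$$

\subsection{Proof of Theorem \ref{T:trace}}

\begin{proof}[Proof of Theorem \ref{T:trace}, part $1$]
Fix $v=(x,i)\in\cW$ with $r(i)\ge m_1$, and let $K=K(i)$. We first show that $(\Phi^+_k(v))_k$ and $(\Phi^-_k(v))_k$ are independent. They involve $H$ through two collections:
\begin{itemize}[nosep]
\item for $\Phi^+$, the right increments at $x$ of $H^\mu(\cdot,i)$, $\mu>1$;
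\item for $\Phi^-$, the left increments at $x$ of $H^\mu(\cdot,i+1)$ and the gaps $H^\mu(x,i)-H^\mu(x,i+1)$, $\mu<1$.
\end{itemize}
The function $H^\mu(\cdot,i)-H^\mu(\cdot,i+1)$ is nonnegative. It vanishes somewhere to the left of $x$, because $B_i+H^\mu(\cdot,i+1)$ has negative slope. So each gap is determined by the left increments of $H^\mu$ on lines $i$ and $i+1$. By Lemma \ref{L:horizon}(iii) with $\beta_0=-B_i(x+\cdot)$, the two collections are independent. By symmetry, so are the two corresponding collections for $G$. Finally, the $H$-collections are functions of $H(\cdot,i+1)$ and the right increments of $B_i$ at $x$, and the $G$-collections are functions of $G(\cdot,i-1)$ and the left increments of $B_i$ at $x$. So all four are independent.

The same description shows that $(\Phi^+_k(v))_{k\le K}\eqd(M_k-J_k)_{k\le K}$, in the notation of Proposition \ref{P:multiscale}. Take $t_k=m_k^{1/3}\om_k^{-3}$. Using $\om_k/2\le m_{k+1}/m_k\le\om_k$ and $\om_{k+1}\ge\om_k^{1-\ep}$, we get
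$$
\frac{\delta_k}{t_k}=\om_k^{-1},\qquad\frac{t_k}{t_{k+1}}\le(2/\om_k)^{1/3},\qquad\la_kt_{k+1}\le\om_k^{4/3}\om_{k+1}^{-3}\le\om_k^{-1}.
$$
The $m_k$ are distinct dyadic numbers at most $\theta n$, so \eqref{E:summable} holds for small $\theta$. Also $t_1\ge\om_0/2$, so $e^{-t_1/8}\le n^{-1/3}\le\la_K$ for large $n$. Therefore $\p(v\in A)\le C\la_K^2$.

By the choice of $K$, we have $\theta r(i)\le m_{K+1}\le n(m_K/n)^{1-\ep}$. Hence
$$
\p(v\in A)\le Cn^{-2/3}(n/m_K)^{2/3+2\ep}\le C_\theta\, n^{-2/3}(n/r(i))^{3/4}.
$$
Integrating over $x$ and summing over $i$ gives $O(n)$. The lines with $r(i)<m_1$ contribute $O(m_1n^{2/3})=O(n)$.
\end{proof}

For part $2$ we need two regularity statements. The first concerns the centered fields $\tilde H^\mu(x,i)=H^\mu(x,i)+\mu x+i/\mu$ and $\tilde G^\mu(x,i)=G^\mu(x,i)-\mu x-i/\mu$.

\begin{lemma}\label{L:fields}
With probability at least $1-C\theta$ the following holds, where $C$ does not depend on $\theta$. For all $k\le K_*$, $\mu\in\{1,1\pm\la_k\}$, $F\in\{\tilde G^\mu,\tilde H^\mu\}$ and $v\in\cW$, and all points $v+(d,j)$ on lines $0,\dots,n$ with $d\in\R$ and $|j|\le m_k$,
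\begin{equation}\label{E:fields}
|F(v+(d,j))-F(v)|\le\frac{\la_k}{100}\big(\la_km_k+|d-j|\big).
\end{equation}
\end{lemma}

\begin{proof}
Drop the index $k$. On each line $H^\mu$ is a Brownian motion with drift $-\mu$. So Lemma \ref{L:time}, together with symmetry for $G$, gives
$$
F(v+(d,j))-F(v)=O_*\big(|j|^{1/3}+|d-j/\mu^2|^{1/2}\big)
$$
for any two points on lines $0,\dots,n$. For a point $v_0$ and $l\ge0$, let $\Pi_l$ be the set of points $v_0+(d,j)$ on these lines with $|j|\le2m$ and $|d-j|\le2^l\la m$. We have $|\mu^{-2}-1|\le C\la$ and $m^{1/3}\le\sqrt{\la m}$. So by Lemma \ref{L:chain}, the oscillation of $F$ on $\Pi_l$ is $O_*(\sqrt{2^l\la m})$. Since $\la^3m=\om^3$, Markov's inequality with exponent $2/\ep$ shows that this oscillation exceeds $2^l\la^2m/200$ with probability at most $C2^{-l}(m/n)^3$.

Choose $C(n/m)^2$ centers $v_0$ so that each $v\in\cW$ equals some $v_0+(d_0,j_0)$ with $|j_0|\le m$ and $|d_0-j_0|\le\la m$. Then $v$ and $v+(d,j)$ lie in a common $\Pi_l$ with $2^l\la m\le2(\la m+|d-j|)$. A union bound over $l$, the centers and $k$ gives failure probability $C\sum_km_k/n\le C\theta$.
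\end{proof}

By Proposition \ref{P:uniform}, we can fix $\Gamma'$ such that with probability at least $1-\eta/2$, the bound \eqref{E:shape} holds with $\Gamma'$ in place of $\Xi$.

\begin{lemma}\label{L:regular}
On this event the following holds for large $n$, with a constant $C_1$ that does not depend on $\theta$. Let $\gamma$ be a $T$-crossing that is a geodesic in an environment $f$ which is $(\alpha,\Gamma)$-close to $B$. If $m\ge m_0$ is dyadic and $p,\ p+(d,m)\in\gamma$, then $|d-m|\le C_1m^{2/3}\om(m)^{1/2}$.
\end{lemma}

\begin{proof}
Let $\gamma$ run from line $i_0$ to line $i_1$, so that $i_1-i_0\ge cn$. We use downward induction on $m$. If $3m>i_1-i_0$, the claim follows from $|d-m|\le2bn^{2/3}$. Otherwise the given points are two consecutive members of a triple $p'\le v\le q'$ on $\gamma$ with $v-p'=(d_1,m)$ and $q'-v=(d_2,m)$. Let $d'=d_1+d_2$. By induction and since $\la_0\to0$, we have $d'\le4m$. So all three pairs lie in $\cP_m$ or $\cP_{2m}$. Now $f[p'\to q']=f[p'\to v]+f[v\to q']$, so closeness and \eqref{E:shape} give
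$$
Cm^{1/3}\om(m)\ge2\sqrt{2md'}-2\sqrt{md_1}-2\sqrt{md_2}\ge\frac{\sqrt m\,(d_1-d_2)^2}{(2d')^{3/2}}\ge\frac{c(d_1-d_2)^2}m.
$$
Thus $|d-m|\le\frac12|d'-2m|+\frac12|d_1-d_2|\le(2^{-1/3}C_1+C)m^{2/3}\om(m)^{1/2}$, where $C$ does not depend on $C_1$. This closes the induction if $C_1$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:trace}, part $2$]
Take $\theta$ so small that Lemma \ref{L:fields} fails with probability at most $\eta/2$, and $\om_k\ge\max\{4\Gamma,64C_1^2\}$ for all $k\le K_*$. Work on the events of the last two lemmas. Let $\gamma$ and $f$ be as in Lemma \ref{L:regular}, let $v=(x,i)\in\gamma$ with $r(i)\ge m_1$, and let $k\le K(i)$. By symmetry it is enough to show that $\Phi_k^+(v)\le\delta_k$. Drop the index $k$, and write $G=G^{1-\la}$ and $H=H^{1+\la}$. For $y\ge x$, we must bound
\begin{equation}\label{E:target}
\big[G(y,i-1)-G(v)\big]+\big[H(y,i)-H(v)\big].
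\end{equation}
If $y-x\ge\la m/8$, then \eqref{E:fields} bounds this by $-2\la(y-x)+\frac{\la}{50}(\la m+y-x)\le0$. So assume that $y-x\le\la m/8$.

Since $m\le r(i)$, the path $\gamma$ contains points $p=(x_p,i-m)$ and $q=(x_q,i+m)$. By Lemma \ref{L:regular}, $x_p$ and $x_q$ are within $\la m/8$ of $x-m$ and $x+m$. As $\gamma$ is an $f$-geodesic, closeness gives
\begin{equation}\label{E:deficit}
B[p\to q]-B[p\to v]-B[v\to q]\le4\Gamma m^{1/3}\om^{-5}\le\delta.
\end{equation}

Let $w=(y,i)$, and choose $w'=(x+m+\zeta,i+m)$ with $B[w\to w']=H(w)-H(w')$. By \eqref{E:super}, $H(w)-H(w')\le H^1(w)-H^1(w')$. Insert the linear parts, apply \eqref{E:fields} from $v$ to each of $w,w'$, and divide by $\la$. The result is
$$
\zeta-(y-x)+m-\frac m{1+\la}\le\frac{3\la m+|\zeta|}{50}.
$$
For large $n$ the left side is at least $\zeta+\frac23\la m$. This forces $\zeta\le-\la m/2$, so $w'$ lies to the left of $q$. Hence geodesics from $v$ to $q$ and from $w$ to $w'$ meet. By \eqref{E:super} and \eqref{E:cross},
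\begin{equation}\label{E:H-side}
H(y,i)-H(v)\le B[w\to w']-B[v\to w']\le B[(y,i)\to q]-B[v\to q].
\end{equation}

Now let $w=(y,i-1)$, and choose $w'=(x-m+\zeta,i-m)$ with $B[w'\to w]=G(w)-G(w')$. Comparing with $G^1$ in the same way gives
$$
\zeta-(y-x)-m+\frac{m-1}{1-\la}\le\frac{3\la m+|\zeta|}{50}.
$$
Again the left side is at least $\zeta+\frac23\la m$, so $w'$ lies to the left of $p$. A geodesic from $p$ to $v$ leaves line $i-1$ weakly to the left of $w$, so it meets any geodesic from $w'$ to $w$. Therefore
\begin{equation}\label{E:G-side}
G(y,i-1)-G(v)\le B[w'\to w]-B[w'\to v]\le B[p\to(y,i-1)]-B[p\to v].
\end{equation}
Add \eqref{E:H-side} and \eqref{E:G-side}, and use $B[p\to(y,i-1)]+B[(y,i)\to q]\le B[p\to q]$. By \eqref{E:deficit}, the quantity \eqref{E:target} is at most $\delta$.
\end{proof}

\section{Potentials in the limit}

\subsection{Preliminaries on the directed landscape}

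We use the following facts from \cite{DOV}, in addition to \eqref{E:limit} and the almost sure uniqueness of $\pi_u$. The directed landscape is independent on disjoint time intervals, and its values on adjacent intervals compose by maximizing over the intermediate point. Its law is invariant under translations and under $1{:}2{:}3$ scaling. For $c\in\R$ it has the shear symmetry \cite[Lemma 10.2]{DOV}
\begin{equation}\label{E:shear}
\cL(x+cs,s;y+ct,t)\eqd\cL(x,s;y,t)-2c(y-x)-c^2(t-s),
\end{equation}
as functions on $\Rd$. By \cite[Corollary 10.7]{DOV}, there is a finite random $\Xi$ such that
\begin{equation}\label{E:DLshape}
\Big|\cL(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|\le\Xi(1+|x|+|y|)\qquad\text{for all }x,y\in\R,\ 0\le s<t\le1.
\end{equation}
Finally, the rescaled $B$-geodesic from $(0,0)_n$ to $(0,1)_n$ converges in law in the uniform topology \cite[Theorem 1.1]{DOV}. In particular, its maximal distance from the diagonal, divided by $n^{2/3}$, is tight.

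By translation and scaling, we assume from now on that all times lie in $[0,1]$. Path length is additive under concatenation. It is also upper semicontinuous in the uniform norm, being an infimum of continuous functions.

\begin{lemma}\label{L:compact}
Almost surely, for all $s<t$ and $c>0$, the set of paths $\pi:[s,t]\to\R$ with $|\pi(s)|,|\pi(t)|\le c$ and $\|\pi\|_\cL\ge-c(1+\|\pi\|_\infty)$ is compact. In particular, $V$-geodesics exist for every potential $V$.
\end{lemma}

\begin{proof}
Cut such a path at times $r<r'$ and apply \eqref{E:DLshape} to the pieces. This gives $|\pi(r')-\pi(r)|^2\le C(1+\|\pi\|_\infty)(r'-r)$, where $C$ depends only on $c$ and $\Xi$. Taking $r=s$ bounds $\|\pi\|_\infty$, and then the set is equicontinuous. It is closed by upper semicontinuity. The paths whose $V$-length is at least that of an ordinary geodesic lie in a set of this kind, so the $V$-length attains its maximum.
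\end{proof}

For a bounded measurable $h:\R\times\Z\to\R$ and an environment $f$, let $f^h_i(x)=f_i(x)+\int_0^xh(z,i)\,dz$.

\begin{lemma}\label{L:confine}
For all $b_0\ge1$ and $\eta>0$ there is $b\geq b_0$ such that for large $n$ the following event has probability at least $1-\eta$. For every bounded measurable $h$ supported in $\cW(b_0)$, every geodesic of $B^h$ with endpoints in $\cW(b_0)$ stays in $\cW(b)$.
\end{lemma}

\begin{proof}
Let $\gamma^\pm$ be the $B$-geodesics from $(\pm c,0)_n$ to $(\pm c,1)_n$. They are almost surely unique \cite[Lemma B.1]{Ham}. By tightness and translation invariance, we can choose $c$ and $b$ so that with probability at least $1-\eta$ they lie in $\cW(b)$, strictly to the right and to the left of $\cW(b_0)$.

Let $\gamma$ be a geodesic as in the statement, with jump locations $z_i,\dots,z_{j+1}$. Let $z_i^+,\dots,z_{j+1}^+$ be those of $\gamma^+$ on the same lines, and suppose that $z_k>z_k^+$ for some $k$. Replacing $(z,z^+)$ by $(z\wedge z^+,z\vee z^+)$ preserves both pairs of endpoints and the sum of the two $B$-lengths. By uniqueness the second path becomes strictly shorter, so the first becomes strictly longer. Its intersection with $\cW(b_0)$ is unchanged, so its $B^h$-length also increases, a contradiction. The argument for $\gamma^-$ is the same.
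\end{proof}

For a compactly supported potential $V$, define
$$
V_n(z,i)=n^{-2/3}\,V\Big(\frac{z-i}{2n^{2/3}},\frac zn\Big)\mathbf 1(0\le i\le n).
$$
If a path from $p$ to $p+(d,m)$ has length $\ell$, its \textbf{rescaled length} is $n^{-1/3}(\ell-d-m)$. This is additive, and agrees with the normalization in \eqref{E:limit} up to $o(1)$. Let $\gamma_n$ be a path from $(x,s)_n$ to $(y,t)_n$, and call these endpoints $v_n(s),v_n(t)$. For $r\in(s,t)$, let $v_n(r)$ be the last point of $\gamma_n$ with first coordinate $nr$, or the nearer endpoint if there is none. If $v_n(r)=(z,i)$, set $\pi_n(r)=(z-i)/(2n^{2/3})$.

\begin{lemma}\label{L:converge}
Let $V$ be a compactly supported potential and let $u=(x,s;y,t)$. Let $\gamma_n$ be the rightmost geodesic of $B^{V_n}$ from $(x,s)_n$ to $(y,t)_n$, and let $W_n(r)$ be its rescaled $B^{V_n}$-length up to $v_n(r)$. In any coupling where \eqref{E:limit} holds almost surely, $W_n(t)\to\cL^V(u)$ in probability. If the $V$-geodesic is almost surely unique, then also $(\pi_n(r),W_n(r))\to(\pi^V_u(r),W_u^V(r))$ in probability for each $r\in[s,t]$.
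\end{lemma}

\begin{proof}
First consider arbitrary paths in a fixed window $\cW(b)$ with these endpoints, whose rescaled $B$-lengths are bounded below. For fixed $r<r'$, the piece from $v_n(r)$ to $v_n(r')$ has rescaled $B$-length at most $\cL(\pi_n(r),r;\pi_n(r'),r')+o(1)$. By \eqref{E:DLshape}, $\limsup_n|\pi_n(r')-\pi_n(r)|^2\le C(r'-r)$. Pass to a subsequence along which $\pi_n$ converges at rational times. It then converges at all times to a continuous path $\pi$. Applying the same length bound on a partition shows that
\begin{equation}\label{E:usc}
\limsup_n\ \big(\text{rescaled $B$-length from $v_n(r)$ to $v_n(r')$}\big)\le\|\pi|_{[r,r']}\|_\cL .
\end{equation}
By bounded convergence, the contribution of $V_n$ to the rescaled length of this piece tends to $\int_r^{r'}V(\pi(a),a)\,da$.

Choose $b_0$ so that $\cW(b_0)$ contains the support of $V_n$, and so that with probability at least $1-\eta$ all $V$-geodesics for $u$ are bounded by $b_0/2-1$. It is enough to prove convergence on this event, along any subsequence on which the event of Lemma \ref{L:confine} holds.

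Let $\pi^*$ be a $V$-geodesic and let $(r_j)$ be a partition of $[s,t]$. Concatenate $B$-geodesics between the points $(\pi^*(r_j),r_j)_n$. The rescaled $B$-lengths of these paths converge to a limit that is at least $\|\pi^*\|_\cL$. Any subsequential limit path agrees with $\pi^*$ on the partition and has length at least $\|\pi^*\|_\cL$. By Lemma \ref{L:compact}, it is uniformly close to $\pi^*$ if the partition is fine. Hence $\liminf W_n(t)\ge\cL^V(u)$.

The first paragraph now applies to $\gamma_n$. It shows that $W_n(t)\to\cL^V(u)$, and that every subsequential limit $\pi$ is a $V$-geodesic. Since the total lengths converge, the upper bounds \eqref{E:usc} on $[s,r]$ and $[r,t]$ force $W_n(r)\to\|\pi|_{[s,r]}\|^V_\cL$ along that subsequence.
\end{proof}

\subsection{Proof of Theorem \ref{T:potential}}

Fix an admissible set $\Lambda$, with set of times $T$, and compactly supported potentials $U,V$. The potential $U$ is only needed to prove uniqueness. For an environment $f$, let $\cD(f)$ be the following data. For each $(x,s;y,t)\in\Lambda$ and each rational $a\in[-1,1]$, record the rightmost geodesic of $f^{aU_n}$ from $(x,s)_n$ to $(y,t)_n$ and the $f^{aU_n}$-lengths of its initial pieces.

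\begin{prop}\label{P:compare}
For every $\eta>0$ there is $C$ such that for all large $n$ and all measurable $F$ with values in $[0,1]$,
\begin{align*}
\E F(\cD(B^{V_n}))&\le\eta+C\big(\E F(\cD(B))\big)^{1/2},\\
\E F(\cD(B))&\le\eta+C\big(\E F(\cD(B^{V_n}))\big)^{1/2}.
\end{align*}
\end{prop}

\begin{proof}
Choose $b_0$ so that $\cW(b_0)$ contains all the endpoints and the supports of $U_n,V_n$. Let $c=\|U\|_\infty+\|V\|_\infty$. Let $\mathcal H$ be the set of measurable $h$ supported in $\cW(b_0)$ with $|h|\le cn^{-2/3}$. Adding $h\in\mathcal H$ changes last passage values on $\cP_m$ by at most $4cn^{1/3}(m/n)$.

Split $B$ as in \eqref{E:split}. By Lemma \ref{L:confine} and \eqref{E:stable}, there are $b,\Gamma$ such that with probability at least $1-\eta/3$ the following holds. Every $B^h$ with $h\in\mathcal H$ is $(2/5,\Gamma)$-close to $B'$, and all its geodesics between the endpoints given by $\Lambda$ are $T$-crossings. Let $A$ be the set that Theorem \ref{T:trace} assigns to $B'$, with error $\eta/3$ and with auxiliary randomness independent of $(B',\xi)$. By Markov's inequality there is $C_0$ with $\p(|A|>C_0n)\le\eta/3$. Replace $A$ by the empty set when $|A|>C_0n$.

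With probability at least $1-\eta$, all these geodesics lie in $A$, simultaneously for all $h\in\mathcal H$. On this event, the geodesics of $B^h$ are exactly the longest paths among those contained in $A$. So they and the lengths of their pieces depend on $h$ only through $h\mathbf 1_A$. In particular,
\begin{equation}\label{E:same}
\cD(B^{V_n})=\cD(B^{V_n\mathbf 1_A}),\qquad\cD(B)=\cD(B^{V_n-V_n\mathbf 1_A}).
\end{equation}
Now condition on $B'$ and $A$. Adding the drift $\pm V_n\mathbf 1_A$ is a deterministic shift of $\xi$, with squared Cameron--Martin norm at most
$$
n^{1/3}\cdot c^2n^{-4/3}\cdot C_0n=c^2C_0.
$$
The corresponding density has second moment at most $e^{c^2C_0}$. By the Cauchy--Schwarz and Jensen inequalities, with $C=e^{c^2C_0/2}$,
$$
\E F(\cD(B^{V_n\mathbf 1_A}))\le C\big(\E F(\cD(B))\big)^{1/2},\qquad\E F(\cD(B^{V_n-V_n\mathbf 1_A}))\le C\big(\E F(\cD(B^{V_n}))\big)^{1/2}.
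$$
Combine these bounds with \eqref{E:same}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:potential}]
We first record how Proposition \ref{P:compare} passes to the limit. Suppose that $\Psi_n$ are measurable maps into $\R^\N$, and that $\Psi_n(\cD(B^{V_n}))$ and $\Psi_n(\cD(B))$ converge in law to $X$ and $Y$. Then $\E F(X)\le\eta+C(\E F(Y))^{1/2}$ for continuous $F$ with values in $[0,1]$. By approximation in $L^1$ of the sum of the two laws, this extends to indicators of Borel sets. As $\eta$ is arbitrary, $X\ll Y$. Similarly $Y\ll X$.

Assume that $V$ has compact support. For each $u\in\Lambda$, the first part of Lemma \ref{L:converge} now gives
\begin{equation}\label{E:convex}
\big(\cL^{V+aU}(u)\big)_{a\in\Q\cap[-1,1]}\sim\big(\cL^{aU}(u)\big)_{a\in\Q\cap[-1,1]}.
\end{equation}
If $\pi^a$ is an $aU$-geodesic, then
$$
a\int_s^t U(\pi_u(r),r)\,dr\le\cL^{aU}(u)-\cL(u)\le a\int_s^t U(\pi^a(r),r)\,dr.
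$$
By Lemma \ref{L:compact} and the uniqueness of $\pi_u$, we have $\pi^a\to\pi_u$ as $a\to0$. So the right side of \eqref{E:convex} is almost surely differentiable at $a=0$, and hence so is the left side. Each $V$-geodesic $\pi$ gives a supporting line at $0$ to the convex function $a\mapsto\cL^{V+aU}(u)$, with slope $\int_s^t U(\pi(r),r)\,dr$. So this integral is almost surely the same for all $V$-geodesics. Countably many choices of $U$ separate all continuous paths, which proves uniqueness.

Now take $U=0$. By the second part of Lemma \ref{L:converge} and the first paragraph, any countable collection of values of $(\pi^V_u,W^V_u)_{u\in\Lambda}$ is mutually absolutely continuous with the same collection for $V=0$. Every event depends on countably many values, so the theorem holds for compactly supported $V$.

For a general potential, let $V^j$ be compactly supported potentials with $|V^j|\le|V|$ and $V^j=V$ on $[-j,j]^2$. Comparison with $\pi_u$ shows that all $V$-geodesics and $V^j$-geodesics for $u\in\Lambda$ satisfy the bounds of Lemma \ref{L:compact}, with a random $c$ that does not depend on $j$ or $u$. So almost surely, for all large $j$, the potentials $V$ and $V^j$ have the same geodesics and weight functions on $\Lambda$. Uniqueness and absolute continuity follow.
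\end{proof}

\section{Consequences}

\begin{proof}[Proof of Theorems \ref{T:length} and \ref{T:bounded}]
Take $V(x,t)=h'(t)$, where $h'$ is bounded and continuous. Then $\pi_u^V=\pi_u$ and $W^V_u(r)=W_u(r)+h(r)-h(s)$. Let $X$ be the shapes on which we condition, and let $Y\in\R^k$ be the vector of lengths in the theorem. Any translation of $Y$ is produced by a suitable $h$, so Theorem \ref{T:potential} gives $(X,Y+a)\ll(X,Y)$ for all $a\in\R^k$. Applying this to $-a$ and translating shows that $(X,Y+a)\sim(X,Y)$. For a measurable set $E$, Fubini's theorem gives
$$
\int_{\R^k}\p\big((X,Y+a)\in E\big)\,da=\big(\operatorname{Law}(X)\otimes\operatorname{Leb}\big)(E).
$$
The integrand is either zero for all $a$ or positive for all $a$. So the law of $(X,Y)$ has the same null sets as $\operatorname{Law}(X)\otimes\operatorname{Leb}$, and has a strictly positive density with respect to it.
\end{proof}

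\begin{proof}[Proof of Theorem \ref{T:CM}]
Write $\Theta_{\phi,h}(\pi,W)=(\pi+\phi,W-2\phi'\pi+h)$. Let $V$ be a potential with
$$
V(x,t)=2\phi''(t)x-\phi'(t)^2-h'(t)\qquad\text{for }t\in[0,1],
$$
and let $\pi^V,W^V$ correspond to $u=(0,0;0,1)$. We claim that
\begin{equation}\label{E:bend}
(\pi,W)\eqd\Theta_{\phi,h}(\pi^V,W^V).
\end{equation}
Let $\phi_k$ interpolate $\phi$ linearly between the points $j/k$. For a path $\gamma$ from $(0,0)$ to $(0,1)$, let
$$
Z_k(\gamma,r)=\|\gamma|_{[0,r]}\|_\cL-2\int_0^r\phi_k'\,d\gamma-\int_0^r(\phi_k')^2,
$$
where the middle integral is a finite sum. Apply \eqref{E:shear} and a spatial translation separately on each of the independent strips $[j/k,(j+1)/k]$, and compose. This gives a directed landscape on $[0,1]$ in which $(\gamma+\phi_k)|_{[0,r]}$ has length $Z_k(\gamma,r)$. So $Z_k(\cdot,1)$ almost surely has a unique maximizer $\gamma_k$, and
\begin{equation}\label{E:bend-k}
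(\pi,W)\eqd(\gamma_k+\phi_k,Z_k(\gamma_k,\cdot)).
\end{equation}
Summation by parts gives $|\int_0^r\phi_k'\,d\gamma|\le C\|\gamma\|_\infty$ and
$$
\int_0^r\phi_k'\,d\gamma\longrightarrow\phi'(r)\gamma(r)-\int_0^r\phi''\gamma,
$$
uniformly over compact sets of paths. By the first bound and comparison with $\pi$, all the $\gamma_k$ lie in one compact set from Lemma \ref{L:compact}. On this set, uniformly,
$$
Z_k(\gamma,r)=\|\gamma|_{[0,r]}\|_\cL^V+h(r)-2\phi'(r)\gamma(r)+o(1).
$$
Since $\gamma(1)=0$, it follows that $\|\gamma_k\|_\cL^V\to\cL^V(u)$. By upper semicontinuity and uniqueness, $\gamma_k\to\pi^V$. Upper semicontinuity on $[0,r]$ and on $[r,1]$ then gives $\|\gamma_k|_{[0,r]}\|^V_\cL\to W^V(r)$. So \eqref{E:bend} is the limit of \eqref{E:bend-k}.

By \eqref{E:bend} and Theorem \ref{T:potential}, $(\pi,W)\ll\Theta_{\phi,h}(\pi,W)$. The inverse of $\Theta_{\phi,h}$ is $\Theta_{-\phi,-h-2\phi\phi'}$, a map of the same kind. So also $(\pi,W)\ll\Theta_{\phi,h}^{-1}(\pi,W)$. Applying $\Theta_{\phi,h}$ to both sides gives the other direction.
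\end{proof}

We finish by showing that the landscape as a whole does detect a potential.

\begin{prop}\label{P:singular}
Let $V\not\equiv0$ be a compactly supported potential. There is a bounded countable subset of $\Rd$ on which $\cL^V$ and $\cL$ have mutually singular laws.
\end{prop}

\begin{proof}
After a translation, assume that $|V|\ge c>0$ on $[-b,2b]\times[0,b]$ for some $b\in(0,1]$. Let $\varepsilon=b/k$, and for a function $e$ on $\Rd$ set
$$
Z_k(e)=\sum_{j=0}^{k-1}\frac1k\sum_{i=1}^k\Big(e(0,j\varepsilon;i\varepsilon,(j+1)\varepsilon)-\E\cL(0,0;i\varepsilon,\varepsilon)\Big).
$$
The process $\cL(0,0;y,1)+y^2$ is the stationary Airy$_2$ process, whose covariance is $O((1+|y|)^{-2})$ \cite{Wid}. By scaling, for $e=\cL$ each inner average has variance $O(\varepsilon^{4/3})$. These averages are independent, so $Z_k(\cL)\to0$ in probability.

By \eqref{E:DLshape}, a path between one of these pairs of endpoints that reaches $-b$ or $2b$ is shorter than the geodesic by at least $4b^2/\varepsilon-C\Xi$. So for large $k$, all the corresponding geodesics and $V$-geodesics stay in $[-b,2b]$, where $V$ has constant sign. Hence $|Z_k(\cL^V)-Z_k(\cL)|\ge cb$ for large $k$. Along a deterministic subsequence, $Z_k(\cL)\to0$ almost surely, while almost surely $Z_k(\cL^V)\not\to0$.
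\end{proof}

\end{document}
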